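\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator*{\Exp}{\mathbf{E}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\newcommand{\srk}{\rk_{\pm}}
\newcommand{\tdeg}{\deg_{\pm}}
\newcommand{\UPP}{\mathit{UPP}}
\newcommand{\moo}{\{-1,+1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{restated}{Theorem~\ref{thm:main} (Restated)}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A Lifting Theorem for Sign-Rank and\\ Unbounded-Error Communication Complexity}
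\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that threshold degree lifts to sign-rank for every Boolean function, total or partial. Specifically, if $f$ has $n$ variables and threshold degree $d$, then its pattern matrix with blocks of size $m\geq C(n/d)^4$ has sign-rank $m^{\Theta(d)}$ and unbounded-error communication complexity $\Theta(d\log m)$, where $C$ is an absolute constant. In particular, blocks of constant size suffice when $d=\Omega(n)$. The standard method requires $f$ to have a smooth dual polynomial, and the existence of a general lifting theorem was open.
\end{abstract}

\section{Introduction}

In the unbounded-error model of Paturi and Simon~\cite{PS86}, two players with private coins wish to compute a function $F(x,y)$, and their answer need only be correct with probability greater than $1/2$. The cost of the best protocol, $\UPP(F)$, is governed by a linear-algebraic quantity. The \emph{sign-rank} $\srk(F)$ is the least rank of a real matrix whose entries have the signs prescribed by $F$, and $\UPP(F)$ equals $\log\srk(F)$ up to an additive constant. Lower bounds on sign-rank limit the power of depth-two threshold circuits and of learning algorithms that embed their data in halfspaces; see~\cite{RS10}. Such bounds are hard to prove because the entries of the real matrix can have arbitrary magnitudes.

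\subsection{Previous Work and Our Results}

The counterpart of sign-rank for a function $f:\moo^n\to\moo$ is the \emph{threshold degree} $\tdeg(f)$, the least degree of a real polynomial that has the same sign as $f$ at every point. Threshold degree is much better understood than sign-rank. One would therefore like a \emph{lifting theorem}, which turns any function of high threshold degree into a matrix of high sign-rank by composing it with a fixed gadget. Theorems of this kind are known for deterministic communication~\cite{RM99}, randomized communication~\cite{GPW17}, discrepancy and approximate rank~\cite{She09,She11a}, and several other measures.

For sign-rank, the known results have needed more than a degree bound. Sherstov~\cite{She11b} and Razborov and Sherstov~\cite{RS10} showed how to lift threshold degree when it is certified by a \emph{smooth} dual polynomial, one that places substantial weight on nearly every point of the cube. Smooth certificates were then built for particular functions, with applications to constant-depth circuits~\cite{RS10,BT16,SW19}, statistical zero knowledge~\cite{BCHTV17}, and intersections of majorities~\cite{BMT21}. In October 2026, Bun and Juvekar~\cite{BJ26} proved that the class $\mathsf{UPP}^{cc}$ is not closed under intersection. They note that it remains unknown whether a generic lifting theorem holds.

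We prove such a theorem. Let $y\in\moo^{n\times m}$ consist of $n$ blocks of $m$ bits. A vector of pointers $v\in[m]^n$ selects one bit from each block, giving the string $y|_v=(y_{1,v_1},\dots,y_{n,v_n})$. The \emph{$(n,m,f)$-pattern matrix}~\cite{She11a} is
\[
F=\bigl[\,f(w\odot y|_v)\,\bigr]_{(v,w),\,y},
\]
where $w$ ranges over $\moo^n$ and $\odot$ is the coordinatewise product. If $f$ is partial, then so is $F$.

\newcommand{\mainthe}{For every $\epsilon>0$ there is an integer $m_0$ with the following property. Let $f$ be a total or partial Boolean function of $n$ variables, with $d=\tdeg(f)\geq1$. Let $F$ be the $(n,m,f)$-pattern matrix, where $m\geq m_0$. Then
\[
\left(m^{1-\epsilon}\cdot\frac{d^3}{n^3}\right)^{d/2}\;\leq\;\srk(F)\;\leq\;\left(\frac{\e mn}{d}\right)^{d}.
\]
In particular, there is an absolute constant $C$ such that for all $m\geq C(n/d)^4$,
\[
m^{d/10}\leq\srk(F)\leq m^{2d}
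\qquad\text{and}\qquad
\UPP(F)=\Theta(d\log m).
\]}

\begin{theorem}[Main Result]\label{thm:main}
\mainthe
\end{theorem}

Thus blocks of size $O(n^4)$ work for all functions at once. This is the index gadget of polynomial size, the setting of the deterministic and randomized lifting theorems in~\cite{RM99,GPW17}. When $d=\Omega(n)$, the gadget has constant size. For large $m$ the lower bound approaches $m^{d/2}$, which is what the method of~\cite{RS10} gives for a perfectly smooth dual polynomial.

\subsection{Previous Techniques}

The main tool for large lower bounds on sign-rank is due to Forster~\cite{For02}. He showed that the rows and columns of a low-rank matrix in general position can be rescaled so that its average entry is not much smaller in magnitude than its largest. A sign representation normalized in this way correlates with its sign pattern, and spectral bounds apply.

The pattern matrix method~\cite{She09,She11a} supplies the spectral bounds. It starts with a dual polynomial $\psi$, a function that agrees with $f$ in sign and is orthogonal to all polynomials of low degree. The pattern matrix of $\psi$ then has small spectral norm. The difficulty lies in combining the two tools. Forster's normalization controls the magnitudes on average over the whole matrix, whereas $\psi$ may be supported on an exponentially small part of the cube. All the large entries might then fall where $\psi$ vanishes. Smoothness rules this out, but it is a real restriction. For example, every dual polynomial of a partial function vanishes outside the promise.

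\subsection{Our Approach}

One step of our argument resembles the criterion of Gavinsky and Sherstov~\cite{GS10} for nondeterministic and Merlin-Arthur communication. The object that they test is the sum of the sets in a cover. Its sign is known, but its magnitude varies over an exponential range. They test it against a lifted dual polynomial that has no weight of the wrong sign on the set being covered. No cancellation is then possible, however uneven the magnitudes are. We apply a similar test to a sign-representing matrix, whose magnitudes are not bounded at all. To do so, we develop two tools that look only at the entries where the lifted dual polynomial is nonzero.

The first is analogous to the discrepancy bound of~\cite{GS10}. Call the set of entries with $w\odot y|_v=z$ the \emph{fiber} over $z$. We show that the correlation of a low-rank matrix with the lifted $\psi$ is small \emph{relative to the $L_2$ norms of the matrix on the fibers in the support of $\psi$}. The other entries play no part. The proof multiplies $\psi$ by parity and counts dimensions. This step comes from work on monotone span programs~\cite{RPRC16,PR17,RMNPRV20}, which builds on Razborov's rank method~\cite{Raz90}. We add an orthogonal projection that turns the dimension count into an error term of the same small size on every fiber.

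The second tool replaces Forster's normalization. We rescale rows and columns in the manner of Sinkhorn~\cite{Sin64}, weighting the fibers by $|\psi|$. An entropy argument then shows that the rescaled matrix cannot concentrate on a small part of a typical fiber. Its $L_1$ and $L_2$ norms there are therefore comparable, which is what the first tool needs. The argument works best when $\psi$ has \emph{small} support, and Carath\'eodory's theorem always provides such a $\psi$.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and recalls the facts about entropy that we use. Section~\ref{sec:pattern} reviews dual polynomials and pattern matrices. The correlation bound and the resulting criterion appear in Section~\ref{sec:criterion}. Section~\ref{sec:main} contains the rescaling argument and the proof of Theorem~\ref{thm:main}. Section~\ref{sec:apps} gives some consequences.

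\section{Preliminaries}\label{sec:prelim}

A Boolean function of $n$ variables is a mapping $f:D\to\moo$ with $D\subseteq\moo^n$. It is \emph{total} if $D=\moo^n$. We write $[n]=\{1,\dots,n\}$ and take logarithms to base $2$. Every $\psi:\moo^n\to\R$ has a unique expansion
\[
\psi=\sum_{S\subseteq[n]}\hat\psi(S)\chi_S,\qquad\text{where }\chi_S(z)=\prod_{i\in S}z_i.
\]
The threshold degree $\tdeg(f)$ is the least degree of a polynomial $p$ with $f(z)p(z)>0$ for all $z\in D$. For $1\leq d\leq n$, we use the notation and standard estimate
\begin{equation}\label{eqn:binomial}
B(n,d)=\sum_{i=0}^d\binom ni\leq\left(\frac{\e n}{d}\right)^d.
\end{equation}

\subsection{Communication Complexity}

A sign matrix $F$ has entries in $\moo$, some of which may be undefined. A real matrix $M$ \emph{sign-represents} $F$ if $F(x,y)M(x,y)>0$ wherever $F$ is defined. The least rank of such a matrix is $\srk(F)$. Passing to a submatrix cannot increase the sign-rank.

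The quantity $\UPP(F)$ is the least cost of a private-coin protocol that outputs $F(x,y)$ with probability greater than $1/2$ whenever $F(x,y)$ is defined. The problems of polylogarithmic cost form the class $\mathsf{UPP}^{cc}$ of Babai, Frankl, and Simon~\cite{BFS86}. Paturi and Simon~\cite{PS86} proved that
\begin{equation}\label{eqn:ps}
\UPP(F)=\log\srk(F)\pm O(1),
\end{equation}
and their proof applies equally to partial matrices.

\subsection{Entropy}

We write $H$ for Shannon entropy and $I$ for mutual information. Shearer's inequality~\cite{CGFS86} states that if $\xi$ is a random string in $\moo^N$ and each coordinate lies in exactly $c$ of the sets $S_1,\dots,S_q\subseteq[N]$, then $cH(\xi)\leq\sum_tH(\xi|_{S_t})$. We will use it in the following form.

\begin{proposition}\label{prop:shearer}
Let $\xi$ be a random string in $\moo^N$. If each coordinate lies in at most $c$ of the sets $S_1,\dots,S_q$, then
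\[
\sum_{t=1}^q\bigl(|S_t|-H(\xi|_{S_t})\bigr)\leq c\,\bigl(N-H(\xi)\bigr).
\]
\end{proposition}

\begin{proof}
Add singletons to the family until each coordinate lies in exactly $c$ sets. This adds nonnegative terms to the left side. The sizes of the sets now sum to $cN$, and the claim is Shearer's inequality.
\end{proof}

The next fact is a special case of Holevo's bound~\cite{Hol73}. We include a direct proof.

\begin{proposition}\label{prop:holevo}
Let $A$ be a nonzero real matrix of rank at most $r$. Let $(x,y)$ be a random entry, chosen with probability proportional to $A(x,y)^2$. Then $I(x;y)\leq\log r$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the row space of $A$. Then $\nu(y)=\Pi(y,y)/\rk A$ is a probability distribution. Writing $A_x$ for row $x$ and $e_y$ for a standard basis vector, we have
\[
A(x,y)^2=\langle A_x,\Pi e_y\rangle^2\leq\|A_x\|^2\,\Pi(y,y).
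\]
Thus $\Pr[y\mid x]\leq r\nu(y)$. Since relative entropy is nonnegative,
\[
I(x;y)=\Exp\log\frac{\Pr[y\mid x]}{\nu(y)}-\Exp\log\frac{\Pr[y]}{\nu(y)}\leq\log r.\qedhere
\]
\end{proof}

\section{Dual Polynomials and Pattern Matrices}\label{sec:pattern}

\subsection{Dual Polynomials}

The following dual description of threshold degree is standard; see, for example,~\cite{OS10,She09}. We give the proof because we need the bound on the support.

\begin{fact}\label{fact:dual}
Let $f:D\to\moo$ be a Boolean function of $n$ variables with $d=\tdeg(f)\geq1$. Then there is a nonzero $\psi:\moo^n\to\R$ such that
\begin{align}
&\supp\psi\subseteq D\text{ and }f(z)\psi(z)>0\text{ for all }z\in\supp\psi,\label{eqn:dual-sign}\\
&\hat\psi(S)=0\text{ for }|S|<d,\label{eqn:dual-orth}\\
&|\supp\psi|\leq B(n,d).\label{eqn:dual-supp}
\end{align}
\end{fact}

\begin{proof}
For $z\in D$, consider the vector $\bigl(f(z)\chi_S(z)\bigr)_{|S|<d}$. These vectors lie in a space of dimension at most $B(n,d)-1$. Their convex hull contains the origin, for otherwise a separating hyperplane would give a sign representation of $f$ of degree less than $d$. By Carath\'eodory's theorem, the origin is a convex combination of at most $B(n,d)$ of them, with coefficients $\mu(z)$. Put $\psi=f\mu$ on $D$ and $\psi=0$ elsewhere.
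\end{proof}

\subsection{Pattern Matrices and Their Fibers}

Fix $n$ and $m$. The rows and columns of a pattern matrix are indexed by
\[
X=[m]^n\times\moo^n\qquad\text{and}\qquad Y=\moo^{n\times m},
\]
and we write a row as $x=(v,w)$. The fiber over $z\in\moo^n$ is
\[
\Omega_z=\{((v,w),y)\in X\times Y:\ w\odot y|_v=z\}.
\]
The fibers partition $X\times Y$. Each has $m^n2^{nm}$ entries, with $2^{n(m-1)}$ in every row and $m^n$ in every column. For a real matrix $M$ on $X\times Y$, let $\Exp_z[M]$ be the average of its entries over $\Omega_z$, and put
\[
\|M\|_{1,z}=\Exp\nolimits_z\bigl[|M|\bigr],\qquad \|M\|_{2,z}=\bigl(\Exp\nolimits_z[M^2]\bigr)^{1/2}.
\]
Products and powers inside $\Exp_z$ are taken entrywise.

One direction of the lifting theorem is well known.

\begin{proposition}\label{prop:upper}
Let $F$ be the $(n,m,f)$-pattern matrix, and let $d=\tdeg(f)\geq1$. Then $\srk(F)\leq(\e mn/d)^d$.
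\end{proposition}

\begin{proof}
Let $p$ be a polynomial of degree $d$ that sign-represents $f$. Then $[p(w\odot y|_v)]$ sign-represents $F$. Each row of this matrix is a linear combination of the functions $y\mapsto\prod_{i\in S}y_{i,u_i}$, where $|S|\leq d$ and $u\in[m]^S$. There are at most $B(n,d)m^d$ such functions, and (\ref{eqn:binomial}) completes the proof.
\end{proof}

For the other direction, compare the criterion of Gavinsky and Sherstov~\cite{GS10}. It bounds nondeterministic complexity from below by $\log(\alpha/(\beta+\delta))$. Here $\delta$ is the discrepancy of a witness, and $\alpha$ and $\beta$ are the weights that the witness places on the accepted inputs with the right and the wrong sign. Their applications have $\beta=0$. In our setting, the corresponding condition is (\ref{eqn:dual-sign}), and it has the following effect.

\begin{proposition}\label{prop:no-cancel}
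Let $M$ sign-represent the $(n,m,f)$-pattern matrix, and let $\psi$ satisfy \eqref{eqn:dual-sign}. Then
\[
\sum_z\psi(z)\Exp\nolimits_z[M]=\sum_z|\psi(z)|\,\|M\|_{1,z}.
\]
\end{proposition}

\begin{proof}
If $\psi(z)\neq0$, then every entry of $M$ in $\Omega_z$ has the sign of $\psi(z)$.
\end{proof}

\section{A New Criterion for Sign-Rank}\label{sec:criterion}

We now bound the left side of Proposition~\ref{prop:no-cancel} from above. The usual spectral estimate would involve the norm of the entire matrix $M$. The bound below involves only the fibers on which $\psi$ is nonzero, each with weight $|\psi(z)|$.

\begin{theorem}\label{thm:correlation}
Let $1\leq d\leq n$, and let $\psi:\moo^n\to\R$ satisfy $\hat\psi(S)=0$ for $|S|<d$. Then for every real matrix $M$ on $X\times Y$ of rank at most $r$,
\[
\left|\sum_z\psi(z)\Exp\nolimits_z[M]\right|\leq\sqrt{\frac{r\binom nd}{m^d}}\;\sum_z|\psi(z)|\,\|M\|_{2,z}.
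\]
\end{theorem}

\begin{proof}
We work in the space of functions $[m]^n\to\R$, with the inner product $\langle g,h\rangle=\sum_vg(v)h(v)$. Let $W$ be the span of the functions that depend on at most $n-d$ of the coordinates $v_1,\dots,v_n$. Then $\dim W\leq\binom nd m^{n-d}$.

For $w\in\moo^n$, let $V_w$ be the span of the functions $v\mapsto M((v,w),y)$, as $y$ ranges over $Y$. This is the column space of a submatrix of $M$, so $\dim V_w\leq r$. Let $U_w$ be the span of all pointwise products $gh$ with $g\in V_w$ and $h\in W$. Then
\begin{equation}\label{eqn:dimU}
\dim U_w\leq r\binom nd m^{n-d}.
\end{equation}
Let $P_w$ be the orthogonal projection onto $U_w$. Note that it does not depend on $y$. Define
\[
\pi_y(v)=\prod_{i=1}^ny_{i,v_i},\qquad
R((v,w),y)=\pi_y(v)\cdot(P_w\pi_y)(v).
\]
We will show that multiplying $M$ entrywise by $R$ preserves its correlation with $\psi$, although $R$ is small on every fiber.

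\begin{claim}\label{cla:preserve}
$\sum_z\psi(z)\Exp_z[M]=\sum_z\psi(z)\Exp_z[MR]$.
\end{claim}

\begin{proof}
Fix $w$ and $y$. Since $y_{i,v_i}^2=1$,
\[
\psi(w\odot y|_v)\,\pi_y(v)=\sum_{|S|\geq d}\hat\psi(S)\chi_S(w)\prod_{i\notin S}y_{i,v_i}.
\]
As a function of $v$, this lies in $W$. Hence the function
\[
g(v)=M((v,w),y)\,\psi(w\odot y|_v)\,\pi_y(v)
\]
lies in $U_w$, and therefore $\langle g,\pi_y\rangle=\langle g,P_w\pi_y\rangle$. Written out, this says that
\[
\sum_v\psi(w\odot y|_v)M((v,w),y)=\sum_v\psi(w\odot y|_v)M((v,w),y)R((v,w),y).
\]
Sum over $w$ and $y$, and divide by the common size of the fibers.
\end{proof}

\begin{claim}\label{cla:small}
For every $z\in\moo^n$, one has $\Exp_z[R^2]\leq r\binom nd m^{-d}$.
\end{claim}

\begin{proof}
A uniformly random entry of $\Omega_z$ is obtained by choosing $(v,w)$ uniformly, setting $y|_v=w\odot z$, and choosing the other bits of $y$ uniformly and independently. Fix $(v,w)$, and consider distinct $u,u'\in[m]^n$. There is an $i$ with $u_i\neq u'_i$, and at least one of these two pointers differs from $v_i$. The bit that it selects is uniformly random and occurs exactly once in the product $\pi_y(u)\pi_y(u')$. This product therefore has mean zero. It follows that
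\[
\Exp_y\bigl[R((v,w),y)^2\bigr]=\Exp_y\left[\Bigl(\sum_uP_w(v,u)\pi_y(u)\Bigr)^2\right]=\sum_uP_w(v,u)^2=P_w(v,v),
\]
where the last step holds because $P_w$ is symmetric and idempotent. The average of $P_w(v,v)$ over $v$ is $(\dim U_w)/m^n$. Now apply (\ref{eqn:dimU}).
\end{proof}

By the Cauchy--Schwarz inequality, $|\Exp_z[MR]|\leq\|M\|_{2,z}\|R\|_{2,z}$ for each $z$. Together with the two claims, this proves the theorem.
\end{proof}

Suppose that $\psi\neq0$ and that $M$ has no zero entries on the fibers over $\supp\psi$. Define the \emph{flatness} of $M$ with respect to $\psi$ by
\[
\sigma_\psi(M)=\frac{\sum_z|\psi(z)|\,\|M\|_{1,z}}{\sum_z|\psi(z)|\,\|M\|_{2,z}}.
\]
Proposition~\ref{prop:no-cancel} and Theorem~\ref{thm:correlation} together give our criterion.

\begin{corollary}\label{cor:criterion}
Let $M$ sign-represent the $(n,m,f)$-pattern matrix, and let $\psi\neq0$ satisfy \eqref{eqn:dual-sign} and \eqref{eqn:dual-orth}. Then
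\[
\rk M\geq\sigma_\psi(M)^2\cdot\frac{m^d}{\binom nd}.
\]
\end{corollary}

\section{Main Result}\label{sec:main}

It remains to show that every low-rank matrix can be made flat by rescaling its rows and columns. We first do this for block sizes of a convenient form. Until the final proof of this section, fix an integer $k\geq2$ and a prime $q>k$, and put
\begin{equation}\label{eqn:params}
m=q^k,\qquad\theta=\frac1k+\frac{k-1}{q}.
\end{equation}
Observe that $\theta<1$.

We begin with a single fiber. The next theorem says that a low-rank matrix can concentrate on a small part of a fiber only by concentrating on few rows or few columns.

\begin{theorem}\label{thm:fiber}
Let $M$ be a real matrix on $X\times Y$ of rank at most $r$, with no zero entries in $\Omega_z$. Let $(x,y)$ be a random entry of $\Omega_z$, chosen with probability proportional to $M(x,y)^2$. Put
\[
a=\log|X|-H(x),\qquad b=\log|Y|-H(y).
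\]
Then
\[
\log\frac{\|M\|_{2,z}}{\|M\|_{1,z}}\leq\frac{a+b+\log r}{2(1-\theta)}.
\]
\end{theorem}

\begin{proof}
Let $Q$ be the distribution of $(x,y)$, and put
\[
K=\log|\Omega_z|-H(x,y)=n\log m+nm-H(x,y).
\]
On $\Omega_z$ we have $M^2=|\Omega_z|\,\|M\|_{2,z}^2\,Q$. By Jensen's inequality,
\[
\frac{\|M\|_{1,z}}{\|M\|_{2,z}}=\Exp_{(x,y)\sim Q}\Bigl[\bigl(|\Omega_z|\,Q(x,y)\bigr)^{-1/2}\Bigr]\geq2^{-K/2}.
\]
It therefore suffices to prove that
\begin{equation}\label{eqn:K-goal}
K\leq a+b+\theta K+\log r.
\end{equation}

We will partition $\Omega_z$ into rectangles in $q$ different ways. Identify $[m]$ with the set of polynomials of degree less than $k$ over $\F_q$, so that the pointers $v_1,\dots,v_n$ in $x=(v,w)$ are polynomials. For $t\in\F_q$, define the random variables
\begin{align*}
v(t)&=(v_1(t),\dots,v_n(t)),\\
y^t&=\bigl(y_{i,p}:\ i\in[n],\ p\in[m],\ p(t)=v_i(t)\bigr),\\
T_t&=(v(t),y^t).
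\end{align*}
The string $y^t$ has $nm/q$ bits, listed in a fixed order. Their positions are determined by $v(t)$, and they include the $n$ bits of $y|_v$. In particular,
\begin{equation}\label{eqn:HT}
H(T_t)\leq n\log q+\frac{nm}{q}.
\end{equation}

\begin{claim}\label{cla:rect}
For every $t$, one has $I(x;y\mid T_t)\leq\log r$.
\end{claim}

\begin{proof}
Fix a value $\tau$ of $T_t$. It specifies a vector $c\in\F_q^n$ and a bit $\eta_{i,p}$ for each pair $(i,p)$ with $p(t)=c_i$. The entries of $\Omega_z$ with $T_t=\tau$ form exactly the rectangle $X_\tau\times Y_\tau$, where
\begin{align*}
X_\tau&=\{(v,w):\ v_i(t)=c_i\text{ and }w_i=z_i\,\eta_{i,v_i}\text{ for all }i\},\\
Y_\tau&=\{y:\ y_{i,p}=\eta_{i,p}\text{ whenever }p(t)=c_i\}.
\end{align*}
Conditioned on $T_t=\tau$, the pair $(x,y)$ is distributed in proportion to the squared entries of the submatrix of $M$ on $X_\tau\times Y_\tau$. That submatrix has rank at most $r$, and Proposition~\ref{prop:holevo} applies.
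\end{proof}

\begin{claim}\label{cla:col}
$\displaystyle\frac1q\sum_{t}H(y,T_t)\geq nm+n\log q-b-\frac Kk$.
\end{claim}

\begin{proof}
Since $y$ and $v(t)$ determine $y^t$,
\[
H(y,T_t)=H(y)+H(v(t)\mid y)=nm-b+H(v(t)\mid y).
\]
Any $k$ of the vectors $v(t)$ determine $v$ by interpolation. Hence $H(v\mid y)\leq\sum_{t\in S}H(v(t)\mid y)$ for every $S\subseteq\F_q$ of size $k$. Averaging over $S$ gives
\[
\frac1q\sum_tH(v(t)\mid y)\geq\frac1kH(v\mid y).
\]
On $\Omega_z$, the pair $(v,y)$ determines $w$. Thus
\[
H(v\mid y)=H(x,y)-H(y)=n\log m-K+b\geq kn\log q-K,
\]
and the claim follows.
\end{proof}

\begin{claim}\label{cla:row}
$\displaystyle\frac1q\sum_{t}H(x,T_t)\geq n\log m+\frac{nm}{q}-a-\frac{k-1}{q}\,K$.
\end{claim}

\begin{proof}
Since $x$ determines $v(t)$,
\[
H(x,T_t)=H(x)+H(y^t\mid x)=n\log m+n-a+H(y^t\mid x).
\]
Condition on a value of $x$. This fixes the $n$ bits of $y|_v$ and leaves $n(m-1)$ other bits, of which $nm/q-n$ occur in $y^t$. A bit $y_{i,p}$ with $p\neq v_i$ occurs in $y^t$ for at most $k-1$ values of $t$, because $p-v_i$ has at most $k-1$ roots. Apply Proposition~\ref{prop:shearer} to these $n(m-1)$ bits and average over $x$:
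\[
\sum_t\Bigl(\frac{nm}{q}-n-H(y^t\mid x)\Bigr)\leq(k-1)\bigl(n(m-1)-H(y\mid x)\bigr)=(k-1)(K-a).
\]
As $a\geq0$, the claim follows.
\end{proof}

Since $T_t$ is a function of $(x,y)$, we have the identity
\[
H(x,y)=H(x,T_t)+H(y,T_t)-H(T_t)-I(x;y\mid T_t).
\]
Average it over $t$, and substitute (\ref{eqn:HT}) and Claims~\ref{cla:rect}--\ref{cla:row}. The terms $n\log q$ and $nm/q$ cancel, leaving
\[
H(x,y)\geq n\log m+nm-a-b-\theta K-\log r.
\]
This is (\ref{eqn:K-goal}).
\end{proof}

A single rescaling need not make $a$ and $b$ vanish on all fibers at once. We can, however, balance the rows and columns of a suitable mixture of the fibers. The loss is then at most the entropy of the mixture, which is small when $\psi$ has small support.

\begin{theorem}\label{thm:scaling}
Let $\psi:\moo^n\to\R$ have support $Z$ of size $s\geq1$. Let $M$ be a real matrix on $X\times Y$ of rank at most $r$, with no zero entries in $\Omega=\bigcup_{z\in Z}\Omega_z$. Then multiplying the rows and columns of $M$ by suitable positive reals gives a matrix $M^*$ with
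\[
\sigma_\psi(M^*)^2\geq(rs^2)^{-1/(1-\theta)}.
\]
\end{theorem}

\begin{proof}
Let $L$ be the linear space of functions $\gamma:\Omega\to\R$ of the form
\[
\gamma(x,y)=g(x)+h(y),\qquad\text{where }\sum_{x\in X}g(x)=\sum_{y\in Y}h(y)=0.
\]
On $L$, consider the smooth function
\[
\Phi(\gamma)=\sum_{z\in Z}|\psi(z)|\,\|\e^{\gamma}M\|_{2,z},
\]
where $\e^\gamma M$ is the entrywise product. All rows meet $\Omega$ in the same number of entries, and so do all columns. Hence every $\gamma\in L$ sums to zero over $\Omega$, which gives $\max\gamma\geq\|\gamma\|_\infty/|\Omega|$. Since $M$ has no zero entries in $\Omega$, it follows that $\Phi(\gamma)\to\infty$ as $\|\gamma\|_\infty\to\infty$. Thus $\Phi$ attains its minimum on $L$, say at $g^*(x)+h^*(y)$. Define
\[
M^*(x,y)=\e^{g^*(x)}M(x,y)\,\e^{h^*(y)}\qquad\text{for all }(x,y)\in X\times Y.
\]
This matrix has rank at most $r$.

For $z\in Z$, let $Q_z$ be the distribution on $\Omega_z$ proportional to $M^*(x,y)^2$. Let $\lambda$ be the distribution on $Z$ proportional to $|\psi(z)|\,\|M^*\|_{2,z}$. For any $\gamma\in L$,
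\[
\frac{\mathrm d}{\mathrm d\rho}\,\|\e^{\rho\gamma}M^*\|_{2,z}\Big|_{\rho=0}=\frac{\Exp_z[\gamma\,(M^*)^2]}{\|M^*\|_{2,z}}=\|M^*\|_{2,z}\Exp_{Q_z}[\gamma].
\]
By minimality, therefore,
\begin{equation}\label{eqn:stationary}
\sum_{z\in Z}\lambda(z)\Exp_{Q_z}[\gamma]=0\qquad\text{for all }\gamma\in L.
\end{equation}

Now draw $z\sim\lambda$ and then $(x,y)\sim Q_z$. By (\ref{eqn:stationary}), we have $\Exp[g(x)]=0$ for every $g:X\to\R$ with zero sum. Thus $x$ is uniform on $X$. For the same reason, $y$ is uniform on $Y$. Let $a_z$ and $b_z$ be the quantities $a$ and $b$ of Theorem~\ref{thm:fiber} for the matrix $M^*$ and the fiber $\Omega_z$. Then
\[
\Exp_{z\sim\lambda}[a_z]=H(x)-H(x\mid z)\leq H(z)\leq\log s,
\]
and likewise $\Exp_{z\sim\lambda}[b_z]\leq\log s$. By Theorem~\ref{thm:fiber} and Jensen's inequality,
\[
\sigma_\psi(M^*)=\Exp_{z\sim\lambda}\left[\frac{\|M^*\|_{1,z}}{\|M^*\|_{2,z}}\right]
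\geq\Exp_{z\sim\lambda}\left[2^{-\frac{a_z+b_z+\log r}{2(1-\theta)}}\right]
\geq2^{-\frac{2\log s+\log r}{2(1-\theta)}}.\qedhere
\]
\end{proof}

We can now prove the lower bound for the block sizes in (\ref{eqn:params}).

\begin{theorem}\label{thm:special}
Let $m$ and $\theta$ be as in \eqref{eqn:params}. Let $F$ be the $(n,m,f)$-pattern matrix, where $d=\tdeg(f)\geq1$. Then
\[
\srk(F)^2\geq\frac{m^{(1-\theta)d}}{B(n,d)^3}.
\]
\end{theorem}

\begin{proof}
Put $B=B(n,d)$ and $r=\srk(F)$. Let $M$ be a matrix of rank $r$ that sign-represents $F$, and let $\psi$ be given by Fact~\ref{fact:dual}. The support of $\psi$ lies in the domain of $f$, so $M$ has no zero entries on the corresponding fibers. Theorem~\ref{thm:scaling} and (\ref{eqn:dual-supp}) give a rescaling $M^*$ with
\[
\sigma_\psi(M^*)^2\geq(rB^2)^{-1/(1-\theta)}.
\]
The matrix $M^*$ also has rank $r$ and sign-represents $F$. By Corollary~\ref{cor:criterion},
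\[
r\geq(rB^2)^{-1/(1-\theta)}\cdot\frac{m^d}{B}.
\]
Raising both sides to the power $1-\theta$ gives $r^{2-\theta}B^{3-\theta}\geq m^{(1-\theta)d}$, which implies the theorem.
\end{proof}

An arbitrary block size is handled by passing to a submatrix.

\begin{restated}
\mainthe
\end{restated}

\begin{proof}
The upper bound is Proposition~\ref{prop:upper}. For the lower bound, we may assume that $\epsilon<1$. Put $k=\lceil4/\epsilon\rceil$. For all large $m$, Bertrand's postulate gives a prime $q$ with
\[
k^2\leq\tfrac12m^{1/k}\leq q\leq m^{1/k}.
\]
Then $m'=q^k$ satisfies $2^{-k}m\leq m'\leq m$, and the parameter $\theta$ in (\ref{eqn:params}) is at most $2/k\leq\epsilon/2$. The $(n,m',f)$-pattern matrix is a submatrix of $F$. By Theorem~\ref{thm:special} and (\ref{eqn:binomial}),
\[
\srk(F)^2\geq\left(\frac{m^{1-\epsilon/2}}{2^k\,\e^3}\cdot\frac{d^3}{n^3}\right)^d.
\]
This gives the stated bound as soon as $m^{\epsilon/2}\geq2^k\e^3$. The conditions imposed on $m$ depend only on $\epsilon$.

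For the last assertion, take $\epsilon=1/20$ and a sufficiently large constant $C\geq m_0$. If $m\geq C(n/d)^4$, then $(d/n)^3\geq m^{-3/4}$ and $\e n/d\leq m$. The two bounds become $m^{d/10}\leq\srk(F)\leq m^{2d}$, and (\ref{eqn:ps}) gives $\UPP(F)=\Theta(d\log m)$.
\end{proof}

\begin{remark*}
The theorem also holds, with different constants, for the plain index gadget, that is, for the matrix $[f(y|_v)]_{v,y}$. With blocks of size $m$, this matrix is a submatrix of the $(n,m,f)$-pattern matrix. With blocks of size $2m$, it contains that pattern matrix: restrict each block to the strings of the form $(y_i,-y_i)$.
\end{remark*}

\section{On Kernels, Products, and Halfspaces}\label{sec:apps}

We close with three consequences. Throughout, $C$ is the constant of Theorem~\ref{thm:main}.

The \emph{dimension complexity} of a class of Boolean functions is the least $r$ for which the inputs can be mapped into $\R^r$ so that every function in the class becomes a homogeneous halfspace. Equivalently, it is the sign-rank of the matrix whose rows are the functions in the class. A standard choice of map lists the monomials of low degree. For the class of all copies of a given function, no other map does better by more than a polynomial.

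\begin{corollary}
Let $f:\moo^n\to\moo$ have threshold degree $d\geq1$, and let $N\geq16Cn^5$. Consider the class of functions $y\mapsto f(y_{i_1},\dots,y_{i_n})$ on $\moo^N$, where $i_1<\dots<i_n$. Its dimension complexity is between $N^{d/20}$ and $(N+1)^d$.
\end{corollary}

\begin{proof}
The monomials of degree at most $d$ give the upper bound. For the lower bound, put $m=\lfloor N/(2n)\rfloor$. Then $m\geq N/(4n)$, so $m\geq Cn^4$ and $m\geq\sqrt N$. By the preceding remark, the matrix of the class contains the $(n,m,f)$-pattern matrix, whose sign-rank is at least $m^{d/10}$.
\end{proof}

Next, structural theorems about threshold degree carry over to sign-rank. O'Donnell and Servedio~\cite{OS10} proved that threshold degree is additive when total functions on disjoint sets of variables are multiplied. This yields an XOR lemma for pattern matrices.

\begin{corollary}
Let $f:\moo^n\to\moo$ have threshold degree $d\geq1$, and let $F$ be the $(n,m,f)$-pattern matrix with $m\geq C(n/d)^4$. Then for every $\ell\geq1$,
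\[
\srk(F^{\otimes\ell})\geq\srk(F)^{\ell/20}.
\]
\end{corollary}

\begin{proof}
The matrix $F^{\otimes\ell}$ is the pattern matrix of a product of $\ell$ disjoint copies of $f$. That function has $\ell n$ variables and threshold degree $\ell d$. The ratio of the two is still $n/d$, so Theorem~\ref{thm:main} gives $\srk(F^{\otimes\ell})\geq m^{\ell d/10}$. The same theorem gives $\srk(F)\leq m^{2d}$.
\end{proof}

Finally, every function of threshold degree $\Omega(n)$ now gives a communication problem on $O(n)$ bits with unbounded-error complexity $\Omega(n)$, the largest possible. For example, Sherstov~\cite{She13} proved that there is a halfspace $h:\moo^n\to\moo$ for which $h(z')\wedge h(z'')$, on disjoint sets of variables, has threshold degree $\Omega(n)$. Regard $h(z')$ and $h(z'')$ as functions of all $2n$ variables, and take $m$ to be a large constant. Their pattern matrices have sign-rank $O(n)$ by Proposition~\ref{prop:upper}, while the entrywise conjunction has sign-rank $2^{\Omega(n)}$ by Theorem~\ref{thm:main}. The theorem of Bun and Juvekar~\cite{BJ26}, that $\mathsf{UPP}^{cc}$ is not closed under intersection, thus follows from the degree bound alone.

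Two quantitative questions remain. We do not know whether blocks of constant size suffice when $d=o(n)$. For large $m$, our bounds place the exponent of $m$ between $(1/2-o(1))d$ and $(1+o(1))d$, and we do not know its true value.

\end{document}
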